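# The Beilinson–Bloch height pairing exists on every threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bloch and Beilinson defined a height pairing for homologically trivial cycles over number fields. Their construction by arithmetic intersection theory assumes that such cycles extend to an integral model so as to be orthogonal to all vertical cycles. We prove this for one-cycles, in every dimension and with no hypothesis on the reduction. Consequently the height pairing exists unconditionally on every smooth projective threefold. The main tool is a Hodge index theorem for vertical cycles of codimension two. As a second application, we show that the numerical Hodge standard conjecture is a birational invariant of fourfolds in any characteristic, and that the Hodge standard conjecture holds for all uniruled fourfolds.

## 1. Introduction

All Chow groups have rational coefficients. Let $\mathcal X$ be a regular scheme, projective and flat over a Dedekind ring. A cycle is *vertical* if it is supported on closed fibres. A class $\alpha\in CH^p(\mathcal X)$ is *flat* if $\alpha\cdot V=0$ for every vertical cycle $V$ of dimension $p$.

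**Conjecture** (Bloch [Bl], Beilinson [Be], in the form stated in [Zh2, §5]). *Every homologically trivial class on the generic fibre of $\mathcal X$ has a flat extension.*

On an $n$-dimensional variety over a number field, this is the input needed to define the height pairing in codimensions $p$ and $n+1-p$. That pairing supplies the regulator in the Beilinson–Bloch generalization of the Birch and Swinnerton-Dyer conjecture.

### Previous results

For $p=1$ and $p=n$ the theory is classical and gives the Néron–Tate pairing. So the first open case is that of one-cycles on threefolds. The pairing has also been constructed in the following cases:

- varieties with good reduction everywhere, and algebraically trivial cycles (see [Be, Ku1]);
- triple products of curves (Gross–Schoen [GrS]);
- abelian varieties (Künnemann [Ku3]; see also Gu [Gu]);
- products of a curve and a surface (S.-W. Zhang [Zh2]).

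The general results of Bloch–Gillet–Soulé [BlGS], Künnemann [Ku2] and Zhang [Zh1] assume Grothendieck's standard conjectures for the strata of a semistable fibre. For a three-dimensional stratum in positive characteristic, these require homological and numerical equivalence to agree for one-cycles, which is open. Kahn [Ka] studies the analogous problem over function fields.

### New results

**Theorem A.** *Let $R$ be a discrete valuation ring with fraction field $K$, and $\ell$ a prime invertible in $R$. Let $\mathcal X$ be regular, projective and flat over $R$, with smooth generic fibre $X$ of pure dimension $n\ge3$. Suppose $\alpha\in CH^{n-1}(\mathcal X)$ has zero class in $H^{2n-2}(X_{\bar K},\mathbb Q_\ell(n-1))$. Then $\alpha+u$ is flat for some vertical $\mathbb Q$-cycle $u$.*

Let $X$ be a smooth connected projective threefold over a number field $K$, and write $CH^2(X)^0$ for the homologically trivial classes. A *regular alteration* of $X$ is a regular integral scheme $\mathcal T$, projective and flat over $\mathcal O_K$, with a surjective generically finite $K$-morphism $f:\mathcal T_K\to X$. These exist by de Jong's theorem. An *admissible lift* of a class on $\mathcal T_K$ is a lift to the arithmetic Chow group of $\mathcal T$ that is flat and has zero curvature.

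**Theorem B.** *For every such $X$ and every regular alteration $(\mathcal T,f)$, each class in $CH^2(\mathcal T_K)^0$ has an admissible lift. Using admissible lifts, the formula*
$$\langle z,w\rangle_X=\frac1{\deg f}\,\widehat{\deg}\big(\widehat{f^*z}\cdot\widehat{f^*w}\big)$$
*defines a symmetric bilinear form $CH^2(X)^0\times CH^2(X)^0\to\mathbb R$ that is independent of all choices. For a correspondence $\Gamma\in CH^3(X\times X')$ between two such threefolds,*
$$\langle\Gamma_*z,z'\rangle_{X'}=\langle z,\Gamma^*z'\rangle_X .$$

The second application concerns a smooth connected projective fourfold $X$ over an algebraically closed field. Write $N^p(X)$ for codimension $p$ cycles modulo numerical equivalence, and let $H$ be ample. The numerical Hodge standard conjecture $\mathrm{Hdg}(X)$ says that $x^2>0$ for every nonzero $x\in N^2(X)$ with $Hx=0$.

In positive characteristic, the main known cases are abelian fourfolds (Ancona [An]) and squares of K3 surfaces (K. Ito, T. Ito and Koshikawa [IIK]). A proof for all abelian varieties is announced in [OA]. Smooth blow-ups were studied in [It]. This does not yield birational invariance, since weak factorization is unavailable in positive characteristic.

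**Theorem C.** *Let $X$ and $X'$ be smooth connected projective fourfolds over an algebraically closed field $k$.*

*(a) If there is a dominant rational map $X'\dashrightarrow X$, then $\mathrm{Hdg}(X')$ implies $\mathrm{Hdg}(X)$. In particular, $\mathrm{Hdg}$ is a birational invariant.*

*(b) If $X$ is uniruled, then $\mathrm{Hdg}(X)$ holds. So does Grothendieck's original conjecture, for every $\ell\ne\operatorname{char}k$: if $x\in CH^2(X)$ has $\mathrm{cl}_\ell(x)\neq0$ and $\mathrm{cl}_\ell(Hx)=0$, then $x^2>0$.*

No separability is assumed. Part (b) covers all Fano fourfolds, since they are uniruled [Ko, Ch. V].

### Method and scope

The starting point is T. Ito's proof of the weight-monodromy conjecture for $p$-adically uniformized varieties [It, §5.4]. He applies the positivity argument of Steenbrink and M. Saito to the strata of a semistable fibre, with cycles modulo numerical equivalence replacing polarized Hodge structures. Related conditional arguments appear in [BlGS, Ku2]. Ito needs all cohomology of the strata to be algebraic, and needs positivity in every degree.

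Two observations remove these hypotheses for our problem. First, the obstruction to extending a one-cycle is dual to a space of divisors on the components, and the positivity argument on that space needs only the Hodge index theorem. Second, only those divisors have to be lifted to cohomology, and for divisors numerical and homological equivalence agree.

We do not prove that the extension is homologically trivial on the special fibre, which is Beilinson's stronger Conjecture 2.2.5. We also do not prove that the height pairing is nondegenerate. For $n\ge4$ we do not extend cycles of codimension two, which is why Theorem B is restricted to threefolds.

## 2. Standard facts

**(H1) Hodge index theorem.** Let $V$ be smooth, connected and projective of dimension $m\ge2$ over a field, and let $L$ be ample. The form $abL^{m-2}$ on $N^1(V)$ is nondegenerate with exactly one positive direction. Over a non-closed field this follows by passing to an algebraic closure of $H^0(V,\mathcal O_V)$.

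**(H2) Nef version.** Let $P$ be a product of $m-2$ nef classes, and let $e,d\in N^1(V)$ satisfy $e^2P>0$ and $deP=0$. Then $d^2P\le0$, with equality if and only if $dP$ is numerically trivial.

Indeed, the form $abP$ has at most one positive direction, by the Hodge index theorem on complete intersection surfaces and a limit. So it is negative semidefinite on $e^\perp$, and isotropic vectors of $e^\perp$ lie in its radical.

**(M) Matsusaka's theorem.** A numerically trivial $\mathbb Q$-divisor on a smooth projective variety has zero class in geometric $\ell$-adic cohomology.

**(A) Alterations** [dJ, Theorems 4.1, 6.5, 8.2].

1. A projective variety over an algebraically closed field has a smooth projective alteration on which the preimage of a given proper closed subset is a strict normal crossings divisor.
2. An integral projective flat scheme over a complete discrete valuation ring has an alteration that is projective and strictly semistable over a finite extension of that ring.
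3. An integral projective flat scheme over $\mathcal O_K$ has a regular projective alteration.

**(I) Intersection theory** [GS1; Fu, §20.1]. For a regular projective flat scheme over a Dedekind ring, the Chern character identifies $K_0\otimes\mathbb Q$ with $CH^*$. A morphism $\pi$ between two such schemes of equal dimension satisfies
$$\pi^*\alpha\cdot V=\alpha\cdot\pi_*V,\qquad \pi_*\beta\cdot V=\beta\cdot\pi^!V$$
for vertical $V$, where the refined pullback $\pi^!V$ is vertical. Hence $\pi^*$ and $\pi_*$ preserve flatness.

## 3. A Hodge index theorem for vertical cycles

Let $\mathcal X$ be regular of dimension $n+1\ge4$, and let $Y=\sum m_iY_i$ be a divisor with $m_i>0$ and $Y_i$ prime. We assume:

- $Y_{\rm red}$ is projective over a field $k$;
- each $Y_I=\bigcap_{i\in I}Y_i$ is empty or smooth over $k$ of pure dimension $n+1-|I|$;
- $\mathcal O(Y)|_{Y_i}$ is trivial for every $i$.

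In our applications $Y$ is a sum of fibres over a discrete valuation ring or a curve. Fix a line bundle $L$ on $\mathcal X$ that is ample on each $Y_i$.

Consider families $x=(x_{i_0\dots i_a})$ that are alternating in the indices. Let $C^a$ be the space of families of locally constant $\mathbb Q$-valued functions on the $Y_{i_0\dots i_a}$. Let $D^a$ be the space of families of classes in $N^1(Y_{i_0\dots i_a})$. These spaces are finite-dimensional.

Define restriction maps $\rho:C^a\to C^{a+1}$ and $\rho:D^a\to D^{a+1}$, and Gysin maps $\gamma:C^{a+1}\to D^a$, by
$$(\rho x)_{i_0\dots i_{a+1}}=\sum_r(-1)^r\,x_{i_0\dots\widehat{i_r}\dots i_{a+1}}\big|_{Y_{i_0\dots i_{a+1}}},\qquad (\gamma x)_I=\sum_{l\notin I}m_l\,x_{lI}\,[Y_{lI}].$$
Then $\rho^2=0$, and $\rho$ commutes with multiplication $L:C^a\to D^a$.

For $x,y$, each in $C^a$ or $D^a$, put
$$\langle x,y\rangle=\sum_{I=(i_0<\dots<i_a)}m_{i_0}\cdots m_{i_a}\,\deg_{Y_I}(x_Iy_IL^s).$$
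Here $s$ is the exponent that gives a zero-cycle. It is nonnegative in every use below, because $n\ge3$.

The form on $C^a$ is positive definite. By (H1), the form on $D^1$ has one positive direction for each connected component of each $Y_{ij}$. So its positive index is $\dim C^1$. The projection formula gives
$$\langle\rho x,y\rangle=\langle x,\gamma y\rangle\qquad(x\in C^a\text{ or }D^a,\ y\in C^{a+1}).\tag{1}$$

For $c\in C^1$ we compute on $Y_{ij}$:
$$(\rho\gamma c)_{ij}=c_{ij}(m_iY_i+m_jY_j)|_{Y_{ij}}+\sum_{l\ne i,j}m_l(c_{lj}-c_{li})[Y_{lij}],$$
$$(\gamma\rho c)_{ij}=\sum_{l\ne i,j}m_l(c_{ij}-c_{lj}+c_{li})[Y_{lij}].$$
The sum is $c_{ij}\,Y|_{Y_{ij}}=0$. Thus
$$\rho\gamma c=-\gamma\rho c\qquad(c\in C^1).\tag{2}$$

For $v\in D^0$, choose divisors representing the $v_i$, and let $[v]=\sum m_iv_i$, viewed as a cycle of codimension two on $\mathcal X$. Its intersection numbers do not depend on the representatives. Since $m_iY_i|_{Y_i}=-\sum_{j\ne i}m_jY_{ij}$,
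$$L^{n-3}[v]\,[v']=-\sum_{i<j}m_im_j\deg_{Y_{ij}}\big((v_j-v_i)(v'_j-v'_i)L^{n-3}\big)=-\langle\rho v,\rho v'\rangle.\tag{3}$$
Also $[\gamma c]=\sum_{i\ne j}m_im_jc_{ji}[Y_{ij}]=0$ for $c\in C^1$, because $c$ is alternating.

**Theorem 3.1.** *Let $v\in D^0$ satisfy $L^{n-2}\,Y_i\,[v]=0$ for all $i$. Then $L^{n-3}[v]^2\ge0$. If equality holds, then*
$$v\in\gamma C^1+\ker(\rho:D^0\to D^1).$$

*Proof.* Let $Z=\ker(\rho:C^1\to C^2)$, and decompose it orthogonally as $Z=\rho C^0\oplus\mathcal H$.

*Step 1: $\gamma t=0$ for $t\in\mathcal H$.* For $c\in C^0$, equation (1) gives $\langle c,\gamma t\rangle=\langle\rho c,t\rangle=0$. So $(\gamma t)_i\,L^{n-1}=0$ on each $Y_i$. By (1) and (2),
$$\langle\gamma t,\gamma t\rangle=\langle\rho\gamma t,t\rangle=-\langle\gamma\rho t,t\rangle=0.$$
Now (H1) on the $Y_i$ gives $\gamma t=0$.

*Step 2: a maximal positive semidefinite subspace of $D^1$.* Put $J=\gamma\rho C^1$. By (2), also $J=\rho\gamma C^1\subset\rho D^0$. By (1), $J$ is orthogonal to $\ker(\rho:D^1\to D^2)$. In particular it is orthogonal to $\rho D^0$, to $LZ$, and to itself.

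For $c\in C^1$ we have $\langle Lc,\gamma\rho c\rangle=\langle\rho c,\rho c\rangle$. Hence $\gamma$ is injective on $\rho C^1$, and $\dim J=\dim C^1-\dim Z$.

The form is positive definite on $LZ\cong Z$. So $P=LZ\oplus J$ is positive semidefinite, with radical $J$ and dimension $\dim C^1$. This is the positive index of the nondegenerate space $D^1$. Therefore no larger subspace is positive semidefinite.

Suppose $u\in P^\perp$ and $\langle u,u\rangle\ge0$. Then $P+\mathbb Qu$ is positive semidefinite, so $u\in P\cap P^\perp=J$. Thus $P^\perp$ is negative semidefinite, and its isotropic vectors lie in $J$.

*Step 3: $\rho v\in P^\perp$.* We already know that $\rho v\perp J$. The hypothesis and (3), applied with $v'\in LC^0$, give $\rho v\perp L\rho C^0$. For $t\in\mathcal H$, Step 1 gives
$$\langle\rho v,Lt\rangle=\langle\rho v,t\rangle=\langle v,\gamma t\rangle=0.$$

By Step 2 and (3), $L^{n-3}[v]^2\ge0$. If equality holds, then $\rho v=\rho\gamma c$ for some $c\in C^1$, so $v-\gamma c\in\ker\rho$. ∎

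## 4. Proof of Theorem A

### The semistable case

Suppose $\mathcal X$ is strictly semistable over $R$, with residue field $k$ and special fibre $Y=\sum Y_i$. Choose $L$ ample on $\mathcal X$. Define a linear form on $D^0$ by
$$\lambda(v)=\alpha\cdot[v]=\sum_i\deg(\alpha|_{Y_i}\cdot v_i).$$

**Lemma 4.1.** *If $\rho v=0$, then $\lambda(v)=0$.*

*Proof.* By (M), the classes $\mathrm{cl}(v_i)\in H^2(Y_{i,\bar k},\mathbb Q_\ell(1))$ are well defined and agree on the double intersections. Consider the spectral sequence of the closed covering of $Y$:
$$E_1^{a,b}=\bigoplus_{|I|=a+1}H^b(Y_{I,\bar k},\mathbb Q_\ell)\Longrightarrow H^{a+b}(Y_{\bar k},\mathbb Q_\ell).$$
It degenerates at $E_2$. Indeed, after spreading out $Y$ and specializing to a finite field, $E_1^{a,b}$ is pure of weight $b$ by [De]. Hence some $\delta\in H^2(Y_{\bar k},\mathbb Q_\ell(1))$ restricts to $\mathrm{cl}(v_i)$ for every $i$.

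Let $\mathcal X^{sh}$ be the base change of $\mathcal X$ to the strict henselization of $R$. By proper base change, $\delta$ extends to a class in $H^2(\mathcal X^{sh},\mathbb Q_\ell(1))$.

By (I), write $\alpha=\mathrm{ch}_{n-1}(\xi)$ with $\xi\in K_0(\mathcal X)_{\mathbb Q}$. Let $a\in H^{2n-2}(\mathcal X^{sh},\mathbb Q_\ell(n-1))$ be the corresponding component of the $\ell$-adic Chern character of $\xi$. It restricts to $\mathrm{cl}(\alpha|_{Y_i})$ on $Y_{i,\bar k}$, and to zero on $X_{\bar K}$.

The trace map of a flat proper morphism commutes with base change [SGA4, XVIII, 2.9]. So $a\cup\delta$ has the same trace on the geometric special and generic fibres. The first trace is $\lambda(v)$, and the second is zero. ∎

Consider the symmetric form $q(v,v')=L^{n-3}[v][v']$ on $D^0$. An element of its radical satisfies the hypothesis of Theorem 3.1 and attains equality there. So the radical is contained in $\gamma C^1+\ker\rho$.

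The form $\lambda$ vanishes on $\gamma C^1$ because $[\gamma c]=0$. It vanishes on $\ker\rho$ by Lemma 4.1. Therefore $\lambda=q(v_0,\cdot)$ for some $v_0\in D^0$.

Every vertical prime cycle of dimension $n-1$ is a divisor on some $Y_i$. Hence $\alpha-L^{n-3}[v_0]$ is flat.

### The general case

Completing $R$ preserves the regularity of $\mathcal X$, the vertical cycles and their intersection numbers. So we may assume that $R$ is complete and $\mathcal X$ is integral.

By (A2), choose a strictly semistable alteration $\pi:\mathcal X'\to\mathcal X$. The class $\pi^*\alpha$ is homologically trivial on the geometric generic fibre. By the semistable case, $\pi^*\alpha+u'$ is flat for some vertical $u'$. By (I), so is
$$\frac1{\deg\pi}\,\pi_*(\pi^*\alpha+u')=\alpha+\frac{\pi_*u'}{\deg\pi}.$$
This proves Theorem A. ∎

## 5. Proof of Theorem B

Let $\mathcal T$ be regular, integral, projective and flat over $\mathcal O_K$, of dimension four, with generic fibre $T$. We use the commutative ring $\widehat{CH}^*(\mathcal T)_{\mathbb Q}$ of [GS2] and its curvature map $\omega$.

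We also use the real-valued pairing $(\hat\alpha\,|\,W)$ of [BoGS, §2.3] between $\hat\alpha\in\widehat{CH}^2(\mathcal T)$ and two-dimensional cycles $W$. It satisfies
$$\widehat{\deg}\big(\hat\alpha\cdot(W,g)\big)=(\hat\alpha\,|\,W)+\tfrac12\int_{\mathcal T(\mathbb C)}\omega(\hat\alpha)\wedge g,\qquad(\pi^*\hat\alpha\,|\,W)=(\hat\alpha\,|\,\pi_*W).\tag{4}$$
If $W$ lies over a prime $\mathfrak p$, then $(\hat\alpha\,|\,W)=(\alpha\cdot W)\log N\mathfrak p$, where $\alpha$ is the underlying algebraic class.

**Existence of admissible lifts.** Let $z\in CH^2(T)^0$, and choose any extension $\alpha$ to $\mathcal T$. Homological triviality is independent of $\ell$ in characteristic zero, so Theorem A applies at every prime.

At a prime of smooth reduction, vertical cycles are themselves flat, because the fibre has trivial normal bundle. So $\alpha$ is already flat there. Adding the corrections at the finitely many other primes gives a flat extension of $z$.

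The class of $z$ in the cohomology of $\mathcal T(\mathbb C)$ vanishes. By the $dd^c$-lemma, it has a Green current with zero curvature. This gives an admissible lift $\hat z$.

**The pairing on $\mathcal T$.** Put $\langle z,w\rangle_{\mathcal T}=\widehat{\deg}(\hat z\cdot\hat w)$. The function $W\mapsto(\hat z\,|\,W)$ vanishes on vertical cycles, by flatness. It vanishes on principal cycles, by (4) and $\omega(\hat z)=0$. Hence
$$\langle z,w\rangle_{\mathcal T}=(\hat z\,|\,W)$$
for *any* cycle $W$ extending $w$. So the pairing does not depend on $\hat w$. By symmetry it does not depend on $\hat z$.

Let $\pi:\mathcal S\to\mathcal T$ be any $\mathcal O_K$-morphism between two such schemes. By (I), $\pi^*\hat z$ is an admissible lift of $\pi^*z$. Thus (4) gives
$$\langle\pi^*z,w\rangle_{\mathcal S}=\langle z,\pi_*w\rangle_{\mathcal T}.\tag{5}$$

**Correspondences.** Let $\mathcal T'$ be another such scheme, and let $\Delta\subset T\times_KT'$ be an integral threefold. By (A3), its closure in $\mathcal T\times_{\mathcal O_K}\mathcal T'$ has a regular alteration $\mathcal S$, of degree $e$ say. Let $a$ and $b$ be the two projections of $\mathcal S$. Then $e\Delta_*=b_*a^*$ and $e\Delta^*=a_*b^*$. Applying (5) twice gives
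$$\langle\Delta_*z,z'\rangle_{\mathcal T'}=e^{-1}\langle a^*z,b^*z'\rangle_{\mathcal S}=\langle z,\Delta^*z'\rangle_{\mathcal T}.\tag{6}$$
By linearity, the outer terms are equal for all $\Delta\in CH^3(T\times T')$.

Now let $(\mathcal T,f)$ and $(\mathcal T',f')$ be regular alterations of $X$ and $X'$, and take $\Delta=(f\times f')^*\Gamma$. Then $\Delta_*=f'^*\Gamma_*f_*$ and $\Delta^*=f^*\Gamma^*f'_*$. Apply (6) to $f^*z$ and $f'^*z'$, and divide by $\deg f\cdot\deg f'$:
$$\frac1{\deg f'}\langle f'^*\Gamma_*z,f'^*z'\rangle_{\mathcal T'}=\frac1{\deg f}\langle f^*z,f^*\Gamma^*z'\rangle_{\mathcal T}.$$
When $X=X'$ and $\Gamma$ is the diagonal, this proves independence of the alteration. In general it is the asserted adjointness. ∎

## 6. Proof of Theorem C

For a quadratic space $M$, possibly degenerate, let $\nu(M)$ be the largest dimension of a negative definite subspace. It is additive in orthogonal direct sums.

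By (H1), the subspace $H\cdot N^1(X)\subset N^2(X)$ is nondegenerate with $\nu=\dim N^1(X)-1$. Its orthogonal complement is $\{x:Hx=0\}$, which is therefore nondegenerate too. Hence
$$\mathrm{Hdg}(X)\iff\nu(N^2(X))=\dim N^1(X)-1.\tag{7}$$
If $\mathrm{Hdg}(X)$ fails, there is an $x$ with $Hx=0$ and $x^2<0$.

Blowing up a smooth connected centre $B$ with $\dim B\le2$ raises $\dim N^1$ by one. By the blow-up formula [Fu, §6.7], it adds to $N^2$ an orthogonal summand, namely:

- a negative line, if $B$ is a point;
- a hyperbolic plane, if $B$ is a curve;
- $N^1(B)$ with its form negated, if $B$ is a surface.

In each case $\nu$ rises by one. So smooth blow-ups preserve $\mathrm{Hdg}$.

### 6.1. Moving the indeterminacy into fibres

Let $\varphi:X'\dashrightarrow X$ be dominant, and assume $\mathrm{Hdg}(X')$.

**Lemma 6.1.** *After blowing up $X'$ along a sequence of smooth centres, there are a surjective morphism $t:X'\to\mathbb P^1$ and a nonempty finite set $\Sigma\subset\mathbb P^1$ such that $\varphi$ is a morphism outside $t^{-1}(\Sigma)$.*

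*Proof.* We use two resolution theorems.

- A nonzero ideal on a regular projective threefold over a field becomes invertible after a sequence of blow-ups with regular centres [CP, Propositions 4.2 and 4.4].
- A reduced closed subscheme of dimension at most two in a regular excellent scheme has regular strict transform after a sequence of blow-ups with regular centres lying over its singular locus [CJS].

Blow up the base locus of a general very ample pencil to obtain $t$. Its generic fibre is a regular projective threefold over $k(\mathbb P^1)$. By the first theorem, $\varphi$ becomes a morphism on this threefold after successive blow-ups of regular points and curves.

Each of these blow-ups extends to the fourfold as follows. The closure of the centre has dimension at most two, and its singular locus misses the generic fibre. By the second theorem, blow-ups inside closed fibres make its strict transform smooth. We then blow up this strict transform.

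At the end, the indeterminacy locus of $\varphi$ misses the generic fibre. So it lies in finitely many closed fibres. ∎

Replace $X'$ by this blow-up. By (A1), choose a smooth projective alteration $W$ of the closure of the graph of $\varphi$, with generically finite projections
$$X'\xleftarrow{\ g\ }W\xrightarrow{\ f\ }X,$$
such that $Y=(tg)^*\Sigma$ has strict normal crossings support. Choose ample classes $H$, $H'$, $\eta$ on $X$, $X'$, $W$. Put $L=f^*H$ and $h=g^*H'$. The classes $L,h,\eta$ are nef and big, so every monomial of degree four in them is positive.

Let $V^p(W)\subset N^p(W)$ and $V^p(X')\subset N^p(X')$ be spanned by the cycles lying over $\Sigma$. Set
$$A=g^*N^1(X')+V^1(W),\qquad M=g^*N^2(X')+V^2(W).$$
Outside $Y$ we have $f=\varphi g$. By the localization sequence, $f^*N^1(X)\subset A$ and $f^*N^2(X)\subset M$. Also $A\cdot A\subset M$ and $\eta\cdot V^1(W)\subset M$.

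### 6.2. An upper bound for $\nu(M)$

**Lemma 6.2.** $\nu(M)\le\dim A-1$.

*Proof.* Apply Theorem 3.1 to $(W,Y)$, with $n=3$ and ample class $\eta$. It shows that a class in $V^2(W)$ orthogonal to $\eta V^1(W)$ has nonnegative square. Orthogonality to $\eta Y$ is automatic, and $Y\ne0$ in $V^1(W)$. Hence
$$\nu(V^2(W))\le\dim V^1(W)-1.$$
On the other hand, (H1) applied to $H'V^1(X')$ gives
$$\nu(V^2(X'))\ge\dim V^1(X')-1.$$

Put $K^p=V^p(W)\cap\ker g_*$. Then $V^p(W)=g^*V^p(X')\oplus K^p$, and the sum is orthogonal for $p=2$. Subtracting the two inequalities gives $\nu(K^2)\le\dim K^1$.

Finally, $A=g^*N^1(X')\oplus K^1$, and $M$ is the orthogonal sum of $g^*N^2(X')$ and $K^2$. The lemma follows from (7) for $X'$. ∎

### 6.3. An orthogonality lemma

**Lemma 6.3.** *Let $\theta\in N^1(W)$ be nef and big, and let $d\in N^1(W)$ satisfy $L\theta d=0$ in $N^3(W)$. Then $f^*x\cdot\theta d=0$ for every $x\in N^2(X)$.*

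*Proof.* The map $f$ contracts only finitely many divisors. By the moving lemma, we may assume that $x$ is the class of an integral surface $S$ containing the image of none of them. Then $f^{-1}(S)$ contains no divisor.

For large $m$, the members of $|mH|$ containing $S$ embed $X\setminus S$. By Bertini's irreducibility theorem [Jo, Théorème 6.3], a general such member has irreducible preimage in $W\setminus f^{-1}(S)$. Its pullback to $W$ is therefore a multiple of a prime divisor $T\supset f^{-1}(S)$. The class of $T$ is a positive multiple of $L$.

On a smooth projective alteration $\tilde T$ of $T$, we thus have
$$L^2\theta>0,\qquad dL\theta=0,\qquad d^2\theta=0.$$
By (H2), $\theta d$ is numerically trivial on $\tilde T$. So it has degree zero on every surface in $T$. The class $f^*[S]$ is a combination of such surfaces. ∎

### 6.4. Proof of part (a)

Suppose $x\in N^2(X)$ has $Hx=0$ and $x^2<0$. Put $y=f^*x\in M$, so that $Ly=0$ and $y^2<0$. We construct a negative definite subspace of $M$ of dimension $\dim A$, contradicting Lemma 6.2. The rescaling used below follows the pattern of Ito's blow-up argument [It, §3.5]; compare also [dCM].

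Define a filtration by
$$\begin{aligned}
A_0&=\{d\in A:L^3d=0\}, & A_1&=\{d\in A_0:L^2d=0\},\\
A_2&=\{d\in A_1:Lhd=0\}, & A_3&=\{d\in A_2:h^2d=0\},\\
A_4&=\{d\in A_3:L\eta d=h\eta d=0\}, & A_5&=0,
\end{aligned}$$
where all equations are in $N^*(W)$. Since $L\in A$, we have $\dim A_0=\dim A-1$. Choose complements $A_j=B_j\oplus A_{j+1}$, and put
$$q_0(d)=L^2d^2,\quad q_1(d)=2Lhd^2,\quad q_2(d)=h^2d^2,\quad q_3(d)=2(L+h)\eta d^2,\quad q_4(d)=\eta^2d^2.$$

By (H2) with $e=L$, each $q_j$ is negative definite on $B_j$. For $j=3$, apply (H2) to $L\eta$ and $h\eta$ separately. For $j=4$, use also that $\eta^2d=0$ forces $d=0$, by (H1).

Next, $A_3\subset V^1(W)$. Indeed, write $d\in A_3$ as $g^*d'+d''$ with $d''\in K^1$. Pushing $h^2d=0$ forward by $g$ gives $H'^2d'=0$, so $d'=0$.

For $d=\sum d_j\in A_0$ with $d_j\in B_j$, and rational $\varepsilon>0$, define
$$\psi_\varepsilon(d)=Ld_0+(\varepsilon^{-1}L+\varepsilon h)d_1+hd_2+\big(\varepsilon^{-2}(L+h)+\varepsilon^2\eta\big)d_3+\eta d_4.$$
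This lies in $M$, because $L,h\in A$ and $d_3,d_4\in V^1(W)$.

Expand $\psi_\varepsilon(d)^2$. The equations defining the $A_j$ kill every term with a negative power of $\varepsilon$. They also kill every term of order $\varepsilon^0$ involving two different $d_j$. What remains is
$$\psi_\varepsilon(d)^2=\sum_{j=0}^4q_j(d_j)+O(\varepsilon).$$

By Lemma 6.3, $yhd_2=yhd_3=y\eta d_4=0$. Together with $Ly=0$, this gives
$$y\cdot\psi_\varepsilon(d)=\varepsilon\,yhd_1+\varepsilon^2\,y\eta d_3=O(\varepsilon).$$

So as $\varepsilon\to0$, the quadratic form $(s,d)\mapsto(sy+\psi_\varepsilon(d))^2$ on $\mathbb Q\oplus A_0$ converges to the negative definite form $s^2y^2+\sum q_j(d_j)$. It is therefore negative definite for small $\varepsilon$. Hence $\nu(M)\ge\dim A$, a contradiction. ∎

### 6.5. Proof of part (b)

Since $X$ is uniruled, (A1) gives a dominant rational map $\varphi:X'=Z\times\mathbb P^1\dashrightarrow X$ with $Z$ a smooth projective threefold. Let $p:X'\to Z$ be the projection, and let $\sigma=[Z\times\{0\}]$. Then
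$$N^2(X')=p^*N^2(Z)\oplus\sigma\,p^*N^1(Z).$$
The two summands are isotropic and dual to each other. So $\nu(N^2(X'))=\dim N^1(Z)=\dim N^1(X')-1$. By (7) and part (a), $\mathrm{Hdg}(X)$ holds.

For the $\ell$-adic statement it remains to show the following: if $x\in CH^2(X)$ is numerically trivial and $\mathrm{cl}(Hx)=0$, then $\mathrm{cl}(x)=0$. We use a correspondence argument in the style of Bloch and Srinivas.

Let $\Gamma\subset X'\times X$ be the closure of the graph of $\varphi$. Let $W$ now be a smooth projective alteration of $\Gamma$, with projections $g$ to $X'$ and $f$ to $X$. The correspondence
$$[\mathrm{graph}(f)]-(g\times\mathrm{id})^*\Gamma$$
vanishes over a dense open subset of $W$. So it is the pushforward of a class $\Theta\in CH_4(\tilde E\times X)$, where $j:\tilde E\to W$ is a disjoint union of smooth projective alterations of divisors. Consequently
$$f^*x=g^*\Gamma^*x+j_*\Theta^*x.$$

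Here $\Theta^*x$ is a numerically trivial divisor class on $\tilde E$. Write $\Gamma^*x=p^*a+\sigma\,p^*b$. Then $b=p_*\Gamma^*x$ is a numerically trivial divisor class on $Z$. By (M), both have zero cohomology class. With $\pi=pg$, we get $\mathrm{cl}(f^*x)=\pi^*\mathrm{cl}(a)$.

Since $f$ is generically finite, $f^*H$ has degree $c>0$ on the general fibre of $\pi$. The projection formula gives
$$0=\pi_*f^*\mathrm{cl}(Hx)=c\cdot\mathrm{cl}(a).$$
Hence $f^*\mathrm{cl}(x)=0$, and so $\mathrm{cl}(x)=0$. ∎
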